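\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sys}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\val}{\mathsf{val}}
\newcommand{\viol}{\mathsf{viol}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ramp}{\mathsf{ramp}}
\newcommand{\Bridge}{\mathtt{Bridge}}
\newcommand{\Alive}{\mathtt{Alive}}
\newcommand{\List}{\mathsf{List}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Streaming Algorithms via Local Pruning\\ for $2$-to-$2$ Games and Unique Games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
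We show that multi-pass streaming algorithms with close to $\sqrt n$ space can solve NP-hard gap versions of constraint satisfaction problems. For every $\delta>0$ and $d$ there is an $\epsilon>0$ such that, over \emph{every} alphabet $[q]$, one can distinguish $d$-to-$d$ games of value at least $1-\epsilon$ from those of value at most $\epsilon$ with $n^{\delta}\poly(q)$ passes and $n^{1/2+\delta}\poly(q)$ space. For unique games, the same resources separate value $1-\eta^{C}$ from value $1-\eta$, where $C$ depends only on $\delta$. The instances are arbitrary and adversarially ordered. The exponent $1/2$ is optimal, by a lower bound of Fei, Minzer and Wang. It follows that neither NP-hardness nor a semidefinite integrality gap implies a linear lower bound on passes times space.

Our main tool is a locally computable counterpart of the Arora--Barak--Steurer decomposition. We prune the random walk wherever it spreads too slowly, and we show that a lazy recursion decides whether a vertex is pruned at a cost of $n^{1/2+O(\delta)}$. The pruning yields overlapping clusters on which every nearly satisfying labeling can be learned from $n^{O(\delta)}\poly(q)$ samples.
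\end{abstract}

\section{Introduction}

We give streaming algorithms for nearly satisfiable $d$-to-$d$ games and unique games whose guarantees do not deteriorate as the alphabet grows. We first recall these problems and what is known about constraint satisfaction in streams, and then state the results.

\subsection{$d$-to-$d$ Games and their Significance}

A \emph{$d$-to-$d$ game} $\Phi$ has $n$ variables, an alphabet $[q]$, and $m\le\poly(n)$ constraints $(u,v,R)$. Here $u\ne v$ are variables and $R\in\{0,1\}^{q\times q}$ has at most $d$ ones in each row and each column. A labeling $x$ satisfies the constraint if $R(x_u,x_v)=1$, and $\val_\Phi$ is the largest fraction of constraints satisfied by a labeling. \emph{Unique games} are the case $d=1$.

These constraint satisfaction problems (CSPs) are the source of many optimal inapproximability results. The $2$-to-$2$ Games Theorem \cite{DKKMS18,KMS18} states that for every $\epsilon>0$ there is a $q$ for which it is NP-hard to distinguish $2$-to-$2$ games of value at least $1-\epsilon$ from those of value at most $\epsilon$. The Unique Games Conjecture \cite{Kho02}, of which a proof was recently announced \cite{Ope26}, is the same statement for $d=1$. It implies that a basic semidefinite program (SDP) is the best polynomial-time approximation for every CSP \cite{Rag08}. Both problems have subexponential-time algorithms, due to Arora, Barak and Steurer \cite{ABS15} and Steurer \cite{Ste10}, which work with the entire instance.

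\subsection{Streaming Algorithms for CSPs}

A streaming algorithm makes $p$ passes over the constraints, in a fixed adversarial order, and keeps $S$ bits of memory. It is randomized, may err with probability $1/3$, and has no time limit. With $S=\tilde O(n)$ it can approximate the value of any fixed CSP arbitrarily well, so the interest lies in sublinear space.

Saxena, Singer, Sudan and Velusamy \cite{SSSV25} reached the ratio $1/2-\epsilon$ for Max-DICUT in several streaming models by simulating a local algorithm. This line of work now covers every CSP, and the answer is the basic linear program (LP). Its integrality ratio can be approached with constantly many passes and polylogarithmic space \cite{FMW25}, or with one pass and sublinear space \cite{ABF26}. Beating it requires linear space in one pass \cite{STV26,FMW26}, and $pS=\Omega(\sqrt n)$ in general \cite{FMW26}. For some CSPs, such as linear equations on three variables, the last bound improves to $pS=\Omega(n)$ \cite{FMW26}.

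Much less is known in the range between $\sqrt n$ and $n$ (see \cite{Sin25,FMW26}). Random walks test bipartiteness with $\tilde O(\sqrt n)$ space \cite{GR99,FR26}. Sublinear-query algorithms for nearly satisfiable instances were given for expanders and clusterable graphs \cite{PY23,JK24}, and Yoshida \cite{Yos26} gave tolerant testers for unique games on general graphs. A tester with \emph{constant} tolerance on general graphs is posed as an open problem in \cite{FR26}, even for Max-Cut.

Since the LP marks the $\sqrt n$ barrier, one might expect the SDP to mark the linear barrier. Indeed, no polynomial-time algorithm, sublinear or not, can solve the gap problems above over all alphabets unless $\mathrm{NP}\subseteq\mathrm{BPP}$. We show that streaming algorithms can.

\begin{table}[h]
\centering
\begin{tabular}{c|c|c|c|c}
\textbf{Citation} & \textbf{Games} & \textbf{Gap} & \textbf{Passes} & \textbf{Space}\\ \hline
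Folklore & any & any constant gap & $1$ & $\tilde O(n)$\\
\cite{GR99,FR26} & Max-Cut & $1$ vs.\ $1-\eta$ & $O(\log n)$ & $\tilde O(\sqrt n)$\\
\cite{FMW26} & unique & $1$ vs.\ $1/q+\eta$ & $p$ & $\Omega(\sqrt n/p)$\\
This work & $d$-to-$d$ & $1-\epsilon$ vs.\ $\epsilon$ & $O(n^\delta)$ & $O(n^{1/2+\delta})$\\
This work & unique & $1-\eta^C$ vs.\ $1-\eta$ & $O(n^\delta)$ & $O(n^{1/2+\delta})$
\end{tabular}
\caption{Streaming bounds for a fixed alphabet. In the last two rows, $\epsilon$ and $C$ do not depend on $q$.}
\end{table}

\subsection{Our Results}

\paragraph{$d$-to-$d$ games.} Our first algorithm solves the gap problem of the $2$-to-$2$ Games Theorem.\footnote{In both theorems, $\poly(q)$ has an absolute degree, and its coefficients may depend on $\delta,d,\eta$.}

\begin{theorem}[$d$-to-$d$ games]\label{thm:dtod}
For every $\delta>0$ and $d\in\mathbb N$ there is an $\epsilon>0$ such that the following holds for every $q$. A streaming algorithm with $n^{\delta}\poly(q)$ passes and $n^{1/2+\delta}\poly(q)$ space distinguishes $d$-to-$d$ games over $[q]$ with $\val_\Phi\ge1-\epsilon$ from those with $\val_\Phi\le\epsilon$.
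\end{theorem}

\paragraph{Unique games.} When $d=1$, the soundness can be taken close to $1$, with a polynomial loss.

\begin{theorem}[Unique games]\label{thm:ug}
For every $\delta>0$ there is a $C$ such that the following holds for every $\eta\in(0,1/2]$ and every $q$. A streaming algorithm with $n^{\delta}\poly(q)$ passes and $n^{1/2+\delta}\poly(q)$ space distinguishes unique games over $[q]$ with $\val_\Phi\ge1-\eta^C$ from those with $\val_\Phi\le1-\eta$.
\end{theorem}

On bounded-degree instances, both algorithms can also be run with $n^{1/2+\delta}\poly(q)$ adjacency-list queries (Remark~\ref{rem:query}).

\paragraph{Streaming versus polynomial time.} Combining Theorem~\ref{thm:dtod} with the $2$-to-$2$ Games Theorem gives the following.

\begin{corollary}
For every $\delta>0$, there is an NP-hard gap version of a fixed finite CSP that a streaming algorithm solves with $pS=O(n^{1/2+\delta})$.
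\end{corollary}

Likewise, the standard SDP has unique games of SDP value $1-\epsilon$ and true value $\epsilon$ for every $\epsilon>0$ \cite{KV15}. Thus the theorem of \cite{FMW26} that turns LP gaps into $\Omega(\sqrt n)$ lower bounds has no analogue that turns SDP gaps into $n^{1/2+\Omega(1)}$ lower bounds with a fixed exponent.

\paragraph{Optimality.} Fei, Minzer and Wang \cite{FMW26} prove that if a CSP has an instance of LP value $1$ and value $s$, then separating value $1$ from value $s+\eta$ needs $S\ge\max\{\Omega(\sqrt n/p),\,n2^{-O(p)}\}$. The $q$ constraints $x_u-x_v=b \pmod q$ on one pair of variables form such a unique game, with $s=1/q$. So the exponent $1/2$ in our theorems is optimal, and $\Omega(\log n)$ passes are necessary. They also prove that $1$ versus $1-\eta$ needs $pS=\Omega(n)$, for some $\eta>0$, for every CSP of unbounded width. This includes $3$-coloring, which is a $2$-to-$2$ game. So Theorem~\ref{thm:ug} does not extend to $d=2$.

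\section{Our techniques}

We start from the dichotomy of \cite{ABS15}. If the random walk on the constraint graph spreads slowly, there are small sets that it rarely leaves, and these can be treated separately. If it spreads quickly, its operator has few large eigenvalues, and a good labeling can be found by searching a low-dimensional space \cite{Kol11}.

The obstacle to using this in small space is that the decomposition is sequential. Nor can one simply ignore the parts of the graph where the walk is slow. After $\Theta(\log n)$ steps, the signal carried by a labeling has size $n^{-\delta}$, so even a slow region with a vanishing fraction of the vertices can drown it. Removing that region may expose another one, and so on.

\paragraph{Pruning.} We remove slow regions while the walk runs. At time $s$, each vertex has a \emph{load}, which measures how concentrated the surviving walk from that vertex is, relative to a threshold that shrinks geometrically in $s$. The vertex is pruned at a rate equal to its load. This keeps all loads bounded. The load behaves like an $L^{1+\delta}$ norm, and not an $L^2$ norm. As a result, the thresholds range over a factor of only $n^{O(\delta)}$ while the walk spreads over all $n$ vertices.

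\paragraph{Evaluating the pruning locally.} Whether a vertex is pruned at time $s$ depends on earlier decisions along $n^{O(\delta)}$ sampled paths. A direct recursion therefore has size $n^{\Theta(\log n)}$. We instead test each path from its far end, where decisions are cheapest, and drop it at the first failure. The bound on the loads shows that only $2^{O(j)}$ paths reach the test for time $s-j$. The recursion then has expected size $n^{O(\delta)}$. Controlling a randomly truncated recursion tree is also the theme of the multi-pass algorithm in \cite{SSSV25}. The factor $\sqrt n$ arises only from sampling a path with given endpoints, for which we adapt the bidirectional method of \cite{BL15,LBG15}.

\paragraph{Clusters.} Pruned vertices lie in small clusters that retain a constant fraction of the walk. Surviving vertices have low rank. To exploit both facts, we run $1/\delta+1$ prunings, at increasing scales and with rapidly decreasing parameters. Each vertex survives one of them, and the pruning just before that one supplies a cluster around it. On that cluster, the surviving walk effectively has rank $n^{O(\delta)}$.

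\paragraph{Learning.} On a cluster, a nearly satisfying labeling is encoded by vectors attached to $n^{O(\delta)}$ random seeds. The algorithm samples a few clusters, stores a small sample from each, and tries all such vectors. This search is the only step that takes superpolynomial time.

\subsection{Future directions}

Our algorithms use $n^\delta$ passes, and we do not know whether polylogarithmically many suffice. They need completeness very close to $1$: our exponent $C$ is $\delta^{-O(1/\delta)}$, whereas \cite{ABS15} lose only a power that does not depend on $\delta$. We also do not determine the best ratio for Max-Cut or Max-DICUT when $pS=o(n)$.

\subsection*{Outline}

Section~\ref{sec:prelim} sets up notation and the path sampler. Section~\ref{sec:prune} defines the pruning, and Section~\ref{sec:clusters} extracts the clusters. Section~\ref{sec:learn} shows how to learn labelings on them. Section~\ref{sec:algs} proves the two theorems.

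\section{Preliminaries}\label{sec:prelim}

We assume that $I:=1/\delta$ is an integer and $I\ge100$. We will prove bounds with $O(\delta)$ in the exponents, where the hidden constants are absolute; rescaling $\delta$ then gives the theorems. All parameters other than $n$, $m$ and $q$ are constants, $n$ is sufficiently large, and $o(1)$ terms are uniform in the game and in $q$.

\subsection{Games and walks}

Let $V=[n]$ and fix $\gamma\in(0,1]$. Each constraint $(u,v,R)$ gives two \emph{arcs} $(u,v,R)$ and $(v,u,R^\top)$ of weight $1$. Each $u\in V$ also gets a \emph{loop} $(u,u,\mathrm{Id})$ of weight $\gamma(\deg(u)+2m/n)$. We normalize the weights to a probability distribution. The loops then have mass at most $2\gamma$. Let $\viol(x)$ be the mass of the arcs that $x$ violates. It equals the fraction of violated constraints divided by $1+2\gamma$.

Let $\pi$ be the distribution of the tail of a random arc. Then
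\[
\pi(u)\ge 1/N\quad\text{for all }u,\qquad\text{where } N:=3n/\gamma.
\]
Expectations $\E_v$, inner products and norms of functions on $V$ are taken with respect to $\pi$, and $|\cdot|$ is the Euclidean norm on $\mathbb R^q$. For a random arc $(w,z,R)$ out of $w$, define
\[
(Pf)(w)=\E[f(z)],\qquad (MF)(w)=\E[R\,F(z)]\qquad(f:V\to\mathbb R,\ F:V\to\mathbb R^q).
\]
Both operators are self-adjoint, and $\|M\|\le d$. For a path $\sigma$ of consecutive arcs, $P(\sigma)$ is its probability given its first vertex, and $R_\sigma$ is the product of its matrices. Put
\[
K^{(s)}(w,v)=P^s(w,v)/\pi(v).
\]
This kernel is symmetric, is at most $N$, and has $\E_vK^{(s)}(w,v)=1$. Operators act on the first argument of a kernel.

\subsection{Cheap procedures}

\begin{definition}
A randomized procedure is \emph{cheap} if, for every $\zeta\in(0,1)$ and every input, its output can be sampled within total variation distance $\zeta$ using $(N^\delta q/\zeta)^{O(1)}$ passes and $\sqrt N\,(N^\delta q/\zeta)^{O(1)}$ bits. A quantity is \emph{cheaply estimable} if it can be found within error $\zeta$, with probability $1-\zeta$, at the same cost.
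\end{definition}

Sampling from $\pi$ and taking $O(\log N)$ steps of the walk are cheap, by reservoir sampling. A coin whose bias is cheaply estimable is cheap. Suppose a procedure makes an expected $(N^\delta q)^{O(1)}$ calls to cheap procedures, and stores $(N^\delta q)^{O(1)}$ bits per call. Then it is cheap: stop it after $2/\zeta$ times the expected number of calls, and divide the error $\zeta/2$ among the calls. We nest this rule an absolute constant number of times, so we may analyze ideal procedures. Real numbers are kept to $O(\log(Nq/\zeta))$ bits.

\subsection{Sampling paths with given endpoints}

\begin{lemma}\label{lem:bridge}
For $s=O(\log N)$ there is a cheap procedure $\Bridge(w,v,s)$ that returns each length-$s$ path $\sigma$ from $w$ to $v$ with probability
\[
\frac{P(\sigma)}{\pi(v)\,(1+K^{(s)}(w,v))},
\]
and otherwise returns $\bot$. Also, $1+K^{(s)}(w,v)$ is cheaply estimable in relative error.
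\end{lemma}

\begin{proof}
Let $p_0$ be the point mass at $w$. For $1\le a\le s$, write $p_{a-1}P=p_a+r_a$, where $p_a$ keeps the entries larger than $N^{-1/2}$. Each $p_a$ has at most $\sqrt N$ nonzero entries. Once $p_{a-1}$ and the degrees on its support are stored, the input is a stream of increments to $p_{a-1}P$ of total weight at most $1$. The Misra--Gries algorithm \cite{MG82} finds $O(\sqrt N)$ candidates for the support of $p_a$, and another pass computes their values.

Call a path from $w$ \emph{heavy} if its $a$-th vertex is in the support of $p_a$ for every $a$. Then $p_s(v)$ is the probability of the heavy paths ending at $v$. Similarly, $r_a(z)$ is the probability of the length-$a$ paths to $z$ that first cease to be heavy at their last vertex. One pass computes $r_a(z)$ for any stored set of vertices $z$. A path of either kind can be sampled, in proportion to its probability, by tracing it backwards one arc per pass.

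Run the following independent Poisson processes, and return the result of the first event.
\begin{enumerate}
\item At rate $1$, return $\bot$.
\item At rate $p_s(v)/\pi(v)$, return a sampled heavy path to $v$.
\item For each $1\le a\le s$, launch walks of length $s-a$ from $v$ at rate $\sqrt N$. A walk ending at $z$ causes an event with probability $r_a(z)/(\sqrt N\pi(z))\le1$. It returns a sampled path counted by $r_a(z)$, followed by the reversed walk.
\end{enumerate}
By reversibility, each path $\sigma$ from $w$ to $v$ is produced at rate $P(\sigma)/\pi(v)$. The total rate is $1+K^{(s)}(w,v)$, which gives the stated distribution. Only walks launched before the first event of type 1 matter. With probability $1-\zeta$ there are $O(s\sqrt N\log(2/\zeta))$ of them, and we advance them in parallel. Finally, the time of the first event is exponential with mean $1/(1+K^{(s)}(w,v))$, so averaging independent copies gives the estimate.
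\end{proof}

\section{Pruning the random walk}\label{sec:prune}

A pruning has three parameters: an even integer $k$, a number $\mu\in(0,1/2]$, and a \emph{height} $\alpha\in[\delta,1+\delta]$. A \emph{leap} is $k$ steps of the walk, and $U:=P^k$. A path $\sigma$ of $s$ leaps from $w$ to $v$ has \emph{checkpoints} $w=\sigma_s,\sigma_{s-1},\dots,\sigma_0=v$, numbered from the far end. Define
\[
K_s=K^{(ks)},\quad L_s=1+K_s,\quad Q_s=L_s^{1-\delta},\quad \tau_s=N^{2\delta}\mu^s,\quad t=\left\lfloor\frac{(2-\alpha)\delta\log N}{\log(1/\mu)}\right\rfloor .
\]
Then $1\le t\le\log_2N$, and
\begin{equation}\label{eq:tau}
N^{\delta\alpha}\le\tau_t\le N^{\delta\alpha}/\mu,\qquad \mu^{-t}\le N^{2\delta}.
\end{equation}
We have $L_s\le2N$, $\E_vL_s=2$ and $UL_s=L_{s+1}$. Jensen's inequality gives $UQ_s\le Q_{s+1}$. Hence, by Cauchy--Schwarz, every kernel $G$ satisfies
\begin{equation}\label{eq:cs}
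(UG)^2/Q_{s+1}\le U(G^2/Q_s).
\end{equation}

\begin{definition}[Pruning]
Put $G_0=K_0$ and $D_{-1}=D_0=1$. Define the \emph{surviving kernel} $G_s$, the \emph{load} $\ell_s$ and the \emph{survival probability} $D_s$ by
\[
G_s=U(D_{s-1}G_{s-1}),\qquad \ell_s(w)=\frac1{\tau_s}\,\E_v\frac{G_s(w,v)^2}{Q_s(w,v)},\qquad D_s(w)=D_{s-1}(w)\,e^{-\ell_s(w)}.
\]
The first and third formulas apply for $1\le s\le t$, and the second for $0\le s\le t$.
\end{definition}

Explicitly, $G_s(w,v)$ is the sum of $\frac{P(\sigma)}{\pi(v)}\prod_{j=1}^{s-1}D_j(\sigma_j)$ over the paths $\sigma$ of $s$ leaps from $w$ to $v$. In particular $0\le G_s\le K_s$.

\subsection{Bounds on the loads}

\begin{lemma}\label{lem:load}
The following hold at every vertex $w$.
\begin{enumerate}
\item[(a)] $\ell_s\le1/\mu$ for $0\le s\le t$.
\item[(b)] $\sum_{s=0}^tD_{s-1}^2\ell_s\le2/\mu$, and $\sum_{s=1}^tD_{s-1}^2\ell_s\ge(1-D_t^2)/2$.
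\item[(c)] For $\kappa=N^{\alpha+\delta}$, we have $\E_v[G_t\,\one\{L_t>\kappa\}]\le(2/\mu)N^{-\delta^2/2}$.
\item[(d)] If $\alpha=1+\delta$, then $D_t\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $G_s^2/Q_s\le(2N)^\delta K_s$, we have $\ell_s\le(2N)^\delta/\tau_s$. This gives $\ell_0\le1$. For $\alpha=1+\delta$ it gives $\ell_s\le2N^{-\delta^2}$, which proves (d).

By \eqref{eq:cs}, $\ell_{s+1}\le\mu^{-1}U(D_s^2\ell_s)$. Also $D_s^2\ell_s\le\ell_se^{-2\ell_s}\le1$ for $s\ge1$, and $D_0^2\ell_0\le1$. This proves (a).

For (b), the inequality $\ell\le(1+\ell)(1-e^{-\ell})$ gives $D_{s-1}\ell_s\le(1+1/\mu)(D_{s-1}-D_s)$ for $s\ge1$. So the first sum is at most $2+1/\mu\le2/\mu$. The second bound follows from $D_{s-1}^2-D_s^2\le2D_{s-1}^2\ell_s$.

For (c), Cauchy--Schwarz bounds the square of the left side by $\tau_t\ell_t\cdot\E_v[Q_t\one\{L_t>\kappa\}]\le\tau_t\ell_t\cdot2\kappa^{-\delta}$. Apply (a) and \eqref{eq:tau}.
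\end{proof}

\subsection{Evaluating the pruning}

The procedure $\Alive(w,a)$, for $a\le t$, runs a $\mathrm{Poisson}(\mu^{-s})$ number of independent \emph{trials} for each $s=1,\dots,a$. It returns true if and only if none of them succeeds. A trial for time $s$ proceeds as follows.
\begin{enumerate}
\item Walk $s$ leaps from $w$, obtaining a path $\sigma$ to some vertex $v$.
\item Continue with probability $L_s(w,v)^\delta/N^{2\delta}$, and otherwise fail.
\item Let $\sigma'\gets\Bridge(w,v,ks)$, and fail if $\sigma'=\bot$.
\item For $j=1,\dots,s-1$, in this order, call $\Alive(\sigma_j,j)$ and $\Alive(\sigma'_j,j)$ with fresh randomness. Fail as soon as a call returns false. If none does, succeed.
\end{enumerate}

\begin{lemma}\label{lem:alive}
$\Alive(w,a)$ returns true with probability $D_a(w)$, and it is cheap.
\end{lemma}

\begin{proof}
By induction on $a$, a trial for time $s$ succeeds with probability
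\[
\E_v\Big[G_s\cdot\frac{L_s^\delta}{N^{2\delta}}\cdot\frac{G_s}{L_s}\Big]=\mu^s\ell_s(w).
\]
So the number of successes for time $s$ is $\mathrm{Poisson}(\ell_s(w))$. This proves the first claim.

A trial reaches iteration $j$ of step 4 if both paths survive at checkpoints $1,\dots,j-1$. By \eqref{eq:cs} and Lemma~\ref{lem:load}(a), the expected number of trials for time $s$ that do so is
\[
\frac1{\tau_s}\,\E_v\frac{(U^{s-j}G_j)^2}{Q_s}\le\frac{\tau_j}{\tau_s}\,(U^{s-j}\ell_j)(w)\le\mu^{-(s-j)-1}.
\]
Let $c_a$ be the maximum over $w$ of the expected number of trials in $\Alive(w,a)$, recursive calls included. Then $c_0=0$ and
\[
c_a\le c_{a-1}+\mu^{-a}+2\sum_{j=1}^{a-1}\mu^{-(a-j)-1}c_j .
\]
Induction gives $c_a\le\mu^{-5a}$, since $\mu^5+\mu^4+2\mu^3/(1-\mu^4)<1$. Thus $c_t\le N^{10\delta}$. Steps 1--3 are cheap by Lemma~\ref{lem:bridge}.
\end{proof}

\section{Clusters from pruning}\label{sec:clusters}

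\subsection{Cluster systems}

\begin{definition}[Cluster system]
A \emph{cluster system of height $\alpha$} has $O(\log^2N)$ indices $j$, with known weights $\lambda_j>0$. For each $j$ and each $v\in V$, it has a \emph{cluster} $\xi=\xi_{j,v}:V\to[0,1]$ and a function $g=g_{j,v}\ge1/2$ with $\E_wg(w)=1$. Writing $\Sys[\,\cdot\,]=\sum_j\lambda_j\E_v[\,\cdot\,]$, we require:
\begin{enumerate}
\item[(C1)] $\Sys[\xi(w)]\le1$ for every $w$.
\item[(C2)] If $\xi(w)>0$, then $g(w)\ge\max\{N^{\alpha-4\delta},\,\lambda_jN^{-\delta}\}$.
\item[(C3)] Given $j$ and $v$, sampling from the distribution $g\pi$ and tossing a coin of bias $\xi(w)$ are cheap, and $g(w)$ is cheaply estimable in relative error.
\end{enumerate}
\end{definition}

The \emph{trivial system} has one index and $\lambda=\xi=g=1$. Its height is $0$.

\begin{lemma}\label{lem:clusters}
A pruning with parameters $(k,\mu,\alpha)$ yields a cluster system of height $\alpha$ with the following property. For every $S\subseteq\{w:D_t(w)\le1/2\}$ with $\pi(S)\ge\mu$,
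\[
\Sys\,\ip{\one_S\xi}{P^{2k}(\one_S\xi)}\ge\mu^{25/\delta}.
\]
\end{lemma}

\begin{proof}
For $0\le s\le t$, define
\[
\beta_s(w,v)=\frac{D_{s-1}(w)G_s(w,v)}{L_s(w,v)}\in[0,1],\qquad f_s=\frac{\beta_sL_s^{(1+\delta)/2}}{\sqrt{\tau_s}}.
\]
Then $\E_vf_s^2=D_{s-1}^2\ell_s$, so by Lemma~\ref{lem:load}(b) and $\tau_s\ge1$,
\begin{equation}\label{eq:f}
\sum_{s=0}^t\E_vf_s(w,v)^2\le\frac2\mu,\qquad f_s^2\le2N^\delta\beta_s^2L_s .
\end{equation}

\paragraph{The system.} The indices are the pairs $j=(s,h)$, where $1\le s\le t$ and $h$ is a power of $2$ with $N^{\alpha-2\delta}\le h^2\le N^2$. Let $\ramp(y)=\min\{1,\max\{0,y-1\}\}$, and set
\[
\lambda_j=\frac{\mu h^2}3,\qquad g(w)=\frac{L_s(w,v)}2,\qquad \xi(w)=\ramp\Big(\frac{f_s(w,v)}h\Big)\,\ramp\big(N^\delta\beta_s(w,v)\big).
\]
If $\xi(w)>0$ then $h<f_s(w,v)$. Since $\sum_{h<f}h^2\le\frac43f^2$, the first part of \eqref{eq:f} gives (C1). The second part gives $h^2<4N^\delta g(w)$, and hence (C2).

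For (C3), $g\pi$ is an equal mixture of $\pi$ and the endpoint of $s$ leaps from $v$. A coin of bias $\beta_s$ is obtained from one call to $\Bridge$ and at most $s$ calls to $\Alive$. So we can estimate $\beta_s$ within $\zeta N^{-\delta}$, and $L_s$ within relative error $\zeta$. If $\beta_s<N^{-\delta}/2$, the second ramp and its estimate both vanish. Otherwise we know $f_s$ within relative error $O(\zeta)$. Either way, we know $\xi(w)$ within $O(\zeta)$.

\paragraph{Consecutive times are correlated.} Below, $v\sim\pi$, the pair $(w,z)$ is an independent leap with $w\sim\pi$, and sums range over $1\le s\le t$. We suppress the argument $v$. By Lemma~\ref{lem:load}(b),
\[
T:=\sum_s\E[\one_S(w)f_s(w)^2]\ge\tfrac38\pi(S)\ge\mu/4 .
\]
Let $\varrho=L_{s-1}(z)/L_s(w)$, whose mean given $w$ and $v$ is $1$. The definition of $G_s$ and the monotonicity of $D_s$ give
\[
f_s(w)\le\mu^{-1/2}\,\E\big[f_{s-1}(z)\varrho^{(1-\delta)/2}\,\big|\,w,v\big].
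\]
Therefore
\[
T\le\mu^{-1/2}\sum_s\E\big[\one_S(w)f_s(w)f_{s-1}(z)\varrho^{(1-\delta)/2}\big].
\]
Put $\Lambda=\mu^{-8/\delta}$. Given $w$ and $v$, the mean of $\varrho^{1-\delta}\one\{\varrho>\Lambda\}$ is at most $\Lambda^{-\delta}=\mu^8$. By Cauchy--Schwarz and \eqref{eq:f}, the event $\varrho>\Lambda$ contributes at most $\mu^{-1/2}(T\mu^8)^{1/2}(2/\mu)^{1/2}\le T/2$. Hence
\begin{equation}\label{eq:bilinear}
\sum_s\E_v\ip{\one_Sf_s}{Uf_{s-1}}\ge\frac T2\sqrt{\mu/\Lambda}\ge2\mu^{5/\delta}.
\end{equation}

\paragraph{Discarding small values.} Call $(s,w,v)$ \emph{bad} if $\beta_s<2N^{-\delta}$ or $f_s^2<16N^{\alpha-2\delta}$. We claim that every bad triple has $f_s^2\le16N^{-\delta^2}L_s$. In the first case this follows from \eqref{eq:f}. In the second case it is immediate if $L_s\ge N^{\alpha-\delta}$. If $L_s<N^{\alpha-\delta}$, then $f_s^2\le L_s^{1+\delta}/\tau_s\le N^{-\delta^2}L_s$ by \eqref{eq:tau}.

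So the bad triples contribute $o(1)$ to $\sum_s\E f_s^2$. Let $u_s$ be $\one_Sf_s$ with the bad triples set to zero. By \eqref{eq:bilinear} and Cauchy--Schwarz, $\sum_s\E_v\ip{Uu_s}{f_{s-1}}\ge\mu^{5/\delta}$. Another application of Cauchy--Schwarz gives
\[
\sum_s\E_v\ip{u_s}{U^2u_s}=\sum_s\E_v\|Uu_s\|^2\ge\mu^{10/\delta+1}/2 .
\]

\paragraph{Passing to level sets.} Let $w,w'$ be the ends of two consecutive leaps, with $w\sim\pi$. Let $a\le b$ be the two values $u_s(w),u_s(w')$. We have shown $\sum_s\E[ab]\ge\mu^{10/\delta+1}/2$, and \eqref{eq:f} gives $\sum_s\E[b^2]\le4/\mu$. Hence $\sum_s\E[a^2]\ge\mu^{20/\delta+3}/16$.

If $a>0$, let $h$ be the largest power of $2$ with $h\le a/2$. Then $h>a/4$, so $(s,h)$ is an index, and its cluster has $\one_S\xi=1$ at both $w$ and $w'$. The quantity in the lemma is therefore at least $\frac\mu{48}\sum_s\E[a^2]\ge\mu^{25/\delta}$.
\end{proof}

\subsection{A hierarchy that covers almost every vertex}\label{sec:hier}

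Fix $\mu_{-1}\le1/16$ and an even $k_0$. For each \emph{level} $i=0,\dots,I$, define
\begin{equation}\label{eq:params}
k_i=2^ik_0,\quad \alpha_i=(i+1)\delta,\quad \mu_i=\Big(\frac{\mu_{i-1}}{d^{k_i}}\Big)^{300/\delta^2},\quad r_i=\mu_{i-1}^{25/\delta},\quad e_i=\mu_{i-1}^{60/\delta}.
\end{equation}
Let $D^{(i)}$ be the final survival probability $D_t$ of the pruning with parameters $(k_i,\mu_i,\alpha_i)$. The prunings are defined separately; none of them calls another.

Level $0$ uses the trivial system. Level $i\ge1$ uses the system that Lemma~\ref{lem:clusters} obtains from pruning $i-1$. In both cases the height is $\alpha_i-\delta$, and we write $\Sys_i$ for the weighted sum. With each cluster $\xi$ of level $i$ we associate
\[
\omega=\xi D^{(i)},\qquad \psi=P^{k_i}\omega .
\]
Coins of bias $\omega(w)$ and $\psi(w)$ are cheap. By (C1),
\begin{equation}\label{eq:overlap}
\Sys_i[\omega(w)]\le1\quad\text{and}\quad\Sys_i[\psi(w)]\le1\qquad\text{for every }w .
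\end{equation}
Say that level $i$ \emph{covers} $w$ if $\Sys_i[\psi(w)^2]\ge r_i^2/4$.

\begin{theorem}[Covering]\label{thm:cover}
The vertices that no level covers have $\pi$-measure at most $2\mu_{-1}$.
\end{theorem}

\begin{proof}
Let $V_i$ be the set of $w$ for which $i$ is the first level with $D^{(i)}(w)\ge1/2$. These sets partition $V$, by Lemma~\ref{lem:load}(d). Let $S$ be the part of $V_i$ that level $i$ does not cover. It suffices to show that $\pi(S)<\mu_{i-1}$.

Suppose not. Then $\Sys_i\ip{\one_S\xi}{P^{k_i}(\one_S\xi)}\ge r_i$. For $i\ge1$ this is Lemma~\ref{lem:clusters}, and for $i=0$ it follows from $\|P^{k_0/2}\one_S\|^2\ge\pi(S)^2$. Since $\omega\ge\one_S\xi/2$, we get
\[
\frac{r_i}2\le\Sys_i\ip{\one_S\xi}{\psi}\le\big(\Sys_i\|\xi\|^2\big)^{1/2}\big(\Sys_i\|\one_S\psi\|^2\big)^{1/2}<\frac{r_i}2,
\]
a contradiction.
\end{proof}

\section{Learning a labeling on a cluster}\label{sec:learn}

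Fix a level $i$. In this section, $k,\mu,\alpha,t,G_t,L_t$ refer to pruning $i$. Put
\[
\kappa=N^{\alpha+\delta},\qquad J=\lceil N^{15\delta}\rceil,\qquad b_i=\lfloor8d^k/5\rfloor .
\]

\subsection{The decoder}

Fix a cluster. For vertices $w,u$, define the $q\times q$ matrices
\[
H(w,u)=\sum_\sigma\frac{P(\sigma)}{\pi(u)}\prod_{s=1}^{t-1}\omega(\sigma_s)\,R_\sigma,\qquad \tilde H(w,u)=\min\Big\{1,\frac\kappa{L_t(w,u)}\Big\}H(w,u),
\]
where $\sigma$ ranges over the paths of $t$ leaps from $w$ to $u$.

There is a cheap random matrix $\hat H(w,u)$ with mean $\tilde H(w,u)$ and operator norm at most $\kappa d^{kt}$. To draw it, call $\Bridge(w,u,kt)$. If this returns a path $\sigma$, toss coins of biases $\omega(\sigma_1),\dots,\omega(\sigma_{t-1})$ and $\min\{1,L_t(w,u)/\kappa\}$. Output $\kappa R_\sigma$ if all of them succeed, and output $0$ in every other case.

The \emph{seeds} of the cluster are independent samples $u_1,\dots,u_J$ from $g\pi$. A \emph{hypothesis} is a tuple $y=(y_1,\dots,y_J)$ of vectors in $[-N,N]^q$ whose coordinates are multiples of $1/(qN^2)$. Given the seeds and $y$, the random list $\List_y(w)$ is drawn by computing
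\[
\hat F(w)=\sum_{a=1}^J\hat H(w,u_a)\,y_a
\]
with fresh independent matrices, and taking the $\min\{b_i,q\}$ labels with the largest coordinates. When $d=1$, the list has one label.

\begin{lemma}[Learning]\label{lem:learn}
For every labeling $x$, one can choose a hypothesis $y$, depending on the cluster and its seeds, so that
\[
\Sys_i\,\E_{\rm seeds}\,\E_w\big[\psi(w)^2\Pr[x_w\notin\List_y(w)]\big]\le256e_i+8k\,\viol(x)+o(1).
\]
\end{lemma}

\begin{proof}
Let $X(w)$ be the standard basis vector of the label $x_w$, and let $F=M^k(\omega X)$. We show that $\hat F$ can be made close to $F$, and then that $F$ nearly determines $x$. Write $\bar\omega=\E_w\omega(w)$ and $\theta=d^k\mu^{\delta/5}$. By \eqref{eq:params} and \eqref{eq:tau},
\begin{equation}\label{eq:theta}
d^k\theta\le e_i<1,\qquad d^{kt}\theta^{-t}\le N^{2\delta^2/5}.
\end{equation}

\paragraph{A preimage.} The operator $A=\sqrt\omega\,M^k\sqrt\omega$ is positive semidefinite, because $k$ is even. Let $\Pi$ be the projection onto its eigenvalues that are at least $\theta$. Put
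\[
Z=\sqrt\omega\,A^{-(t-1)}\Pi(\sqrt\omega X),\qquad X'=(1-\Pi)(\sqrt\omega X).
\]
Then $Z$ is supported where $\xi>0$, and $\|Z\|^2\le\theta^{-2t}\bar\omega$. Let $H$ act by $(HZ)(w)=\E_u[H(w,u)Z(u)]$. This operator equals $M^k(\omega M^k)^{t-1}$, so $F-HZ=M^k(\sqrt\omega X')$. Hence
\[
\|F-HZ\|^2\le d^k\|M^{k/2}(\sqrt\omega X')\|^2=d^k\ip{X'}{AX'}\le e_i\bar\omega .
\]

\paragraph{Truncation.} Since $\omega\le D_t\le D_s$ for $s\le t$, the matrix $H(w,u)$ has norm at most $d^{kt}G_t(w,u)$. Also $H(u,w)=H(w,u)^\top$, and $H=\tilde H$ wherever $L_t\le\kappa$. By Lemma~\ref{lem:load}(c) and the Schur test, the operator $H-\tilde H$ has norm at most $d^{kt}(2/\mu)N^{-\delta^2/2}$. With \eqref{eq:theta}, it follows that $\Delta_1:=\tilde HZ-F$ satisfies
\[
\|\Delta_1\|^2\le(e_i+o(1))\,\bar\omega .
\]

\paragraph{Sampling.} First take $y_a=Z(u_a)/(Jg(u_a))$. Then $\hat F(w)$ has mean $(\tilde HZ)(w)$ over the seeds and the matrices. By (C2), $g\ge g_0:=N^{\alpha-5\delta}$ on the support of $\xi$, and so $\bar\omega\le1/g_0$. Thus $\Delta_2:=\hat F-\tilde HZ$ satisfies, at every $w$,
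\[
\E|\Delta_2(w)|^2\le\frac{(\kappa d^{kt})^2}J\,\E_u\frac{|Z(u)|^2}{g(u)}\le\frac1J\Big(\frac{\kappa d^{kt}\theta^{-t}}{g_0}\Big)^2\le N^{-\delta}.
\]
We have $|Z(u)|\le\sqrt N\theta^{-t}$, so $|y_a|\le N$. Rounding $y$ to a hypothesis moves $\hat F(w)$ by at most $J\kappa d^{kt}N^{-2}=o(1)$. After the rounding, we still have $\E|\Delta_2(w)|=o(1)$ uniformly.

\paragraph{Decoding.} The vector $F(w)$ is nonnegative, and its coordinates sum to at most $d^k\psi(w)$. Let $\mathsf{err}(w)$ be the expectation, over a leap from $w$ to $z$, of $\omega(z)$ times the indicator that $x$ violates an arc of the leap. Then $F(w)_{x_w}\ge\psi(w)-\mathsf{err}(w)$. By \eqref{eq:overlap}, $\Sys_i\E_w\mathsf{err}(w)\le k\,\viol(x)$.

Suppose that $\mathsf{err}\le\psi/8$ and $|\Delta_1|,|\Delta_2|<\psi/16$ at $w$. Then $\hat F(w)_{x_w}>3\psi/4$, and every label $c$ with $\hat F(w)_c\ge\hat F(w)_{x_w}$ has $F(w)_c>5\psi/8$. There are at most $b_i$ such labels, so $x_w$ is in the list. In all cases, therefore,
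\[
\psi^2\,\one\{x_w\notin\List_y(w)\}\le8\,\mathsf{err}+256|\Delta_1|^2+16\psi|\Delta_2| .
\]
Take expectations and apply \eqref{eq:overlap}.
\end{proof}

\subsection{Optimizing over hypotheses}

A \emph{test} starts at a vertex $w$ and follows $O(1)$ random arcs. At the vertices it visits, it may toss $O(1)$ coins of bias $\psi$ and draw $O(1)$ independent lists. It outputs a number in $[0,1]$. The arcs and coins do not depend on $y$. Let $\phi_y(w)$ be the mean output.

\begin{lemma}[Estimation]\label{lem:est}
For $\mathrm{opt}\in\{\min,\max\}$, the quantity
\[
\Theta_i=\Sys_i\,\E_{\rm seeds}\,\mathop{\mathrm{opt}}_y\ \E_w[\psi(w)\phi_y(w)]
\]
can be found within $o(1)$, with probability $1-o(1)$, using $(N^\delta q)^{O(1)}$ passes and $\sqrt N(N^\delta q)^{O(1)}$ bits.
\end{lemma}

\begin{proof}
Fix $j$, $v$ and the seeds. Draw $w'\sim g\pi$, and toss a coin of bias $\lambda_j\omega(w')/(N^\delta g(w'))$, which is at most $1$ by (C2). Leap from $w'$ to $w$ and run the test there. Record $N^\delta$ times its output if the coin succeeded, and $0$ otherwise. By reversibility, this sample has mean $\lambda_j\E_w[\psi(w)\phi_y(w)]$.

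The arcs, coins and matrices $\hat H$ in a sample do not depend on $y$. We can therefore store them and evaluate the sample on every hypothesis. There are $\exp(O(qJ\log(qN)))$ hypotheses. By Hoeffding's inequality and a union bound, $(N^\delta q)^{O(1)}$ samples estimate all of the means within $N^{-\delta}$, except with probability $1/N$. We optimize by enumerating the hypotheses in memory.

The optimum lies in $[0,N^\delta]$. So for each of the $O(\log^2N)$ indices $j$, averaging it over $N^{O(\delta)}$ independent choices of $v$ and the seeds gives error $O(N^{-\delta})$ with high probability. Every call made is cheap.
\end{proof}

\section{The algorithms}\label{sec:algs}

Each algorithm computes an estimate $\hat\Theta_i$ of $\Theta_i$ at every level, for a suitable test, and compares it with a constant. Lemma~\ref{lem:est} gives the bounds on passes and space. We condition on all $I+1$ estimates having error $o(1)$.

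\subsection{Proof of Theorem~\ref{thm:dtod}}

Take $\mu_{-1}=1/16$ and $k_0=2$. Define the constants
\[
a_i=\frac{r_i^2}{8(I+1)},\qquad s=\frac1d\min_i\Big(\frac{a_i}{2b_i}\Big)^2,\qquad \epsilon=\min\Big\{\frac s{1000},\ \frac{\min_ia_i}{64k_I}\Big\},
\]
which depend only on $\delta$ and $d$. Take $\gamma=\epsilon$.

The test follows two random arcs $(w,z,R)$ and $(z,w',R')$, and tosses a coin of bias $\psi(w')$. It picks uniform labels $c\in\List_y(w)$ and $c'\in\List_y(w')$. It then picks a uniform label $c''$ with $R'(c'',c')=1$, if there is one. It outputs $1$ if the coin succeeded, $c''$ exists and $R(c,c'')=1$, and outputs $0$ otherwise. We use $\mathrm{opt}=\max$, and accept if $\hat\Theta_i\ge s/2$ for some $i$.

\paragraph{Completeness.} Let $\viol(x)\le\epsilon$. By Theorem~\ref{thm:cover}, $\sum_i(4/r_i^2)\,\Sys_i\|\psi\|^2\ge7/8$. So some level has $\Sys_i\|\psi\|^2\ge a_i$. At this level, use the hypotheses from Lemma~\ref{lem:learn}. The bound in that lemma is at most $a_i/2$, by \eqref{eq:params} and the choice of $\epsilon$.

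Let $f(w)$ be $\psi(w)$ times the probability that a uniform label from $\List_y(w)$ equals $x_w$. Then $\Sys_i\E_{\rm seeds}\ip f\psi\ge a_i/(2b_i)$. Since $\ip f\psi=\ip{Pf}{P^{k_i-1}\omega}$ and $\Sys_i\|\omega\|^2\le1$, Cauchy--Schwarz gives
\[
\Sys_i\E_{\rm seeds}\E[f(w)f(w')]=\Sys_i\E_{\rm seeds}\|Pf\|^2\ge ds .
\]
By \eqref{eq:overlap}, the pairs of arcs on which $x$ violates something contribute at most $2\epsilon$. On any other pair, if $c=x_w$ and $c'=x_{w'}$, then $c''=x_z$ with probability at least $1/d$. Hence $\Theta_i\ge s-2\epsilon$, and the algorithm accepts.

\paragraph{Soundness.} Suppose the algorithm accepts, so that $\Theta_i\ge s/3$ for some $i$. For a cluster with its seeds and a maximizing hypothesis, define a random partial labeling. Each vertex $u$ independently follows one of two rules, chosen by a fair coin.
\begin{enumerate}
\item With probability $\psi(u)$, take a uniform label from a fresh $\List_y(u)$.
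\item Follow a random arc $(u,w',R')$. With probability $\psi(w')$, draw a uniform $c'$ from a fresh $\List_y(w')$ and take a uniform label $c''$ with $R'(c'',c')=1$, if there is one.
\end{enumerate}
Draw a Poisson process of such partial labelings, with intensity given by $\Sys_i\E_{\rm seeds}$. By \eqref{eq:overlap}, those that label a given vertex have total intensity at most $1$. If exactly one of them labels a vertex, the vertex keeps that label. Other vertices are labeled arbitrarily.

For a non-loop arc $e$, let $m_e$ be the intensity of the partial labelings that label both ends of $e$ and satisfy it. With probability at least $m_e\exp(-2)$, exactly one of these appears and no other partial labeling touches $e$. In that case $e$ is satisfied.

The tail of $e$ follows rule 1 and its head follows rule 2 with probability $1/4$. So $4m_e$ is at least the value of the test conditioned on its first arc being $e$. Loops contribute at most $2\epsilon$ to $\Theta_i$. Hence
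\[
\val_\Phi\ge\frac{\Theta_i-2\epsilon}{4\exp(2)}>\frac s{100}>\epsilon . \tag*{$\square$}
\]

\subsection{Proof of Theorem~\ref{thm:ug}}

Take $d=1$, $\gamma=1$ and $\mu_{-1}=\eta/16$. Since $d=1$, the numbers $\mu_i$ do not depend on $k_0$, so we may set
\[
k_0=2\lceil\mu_I^{-2}\rceil,\qquad\epsilon=\mu_I^4 .
\]
Then $\epsilon\ge\eta^C$ for $C=20(300/\delta^2)^{I+1}$. Also $k_i\epsilon\le\mu_I\le e_i$ for every $i$.

The walk stays in place with probability at least $1/2$, so the spectrum of $P$ lies in $[0,1]$. Since $y^{2k}(1-y)\le1/(2k)$ on $[0,1]$, a random arc $(w,z)$ satisfies $\E(\psi(w)-\psi(z))^2\le\|\omega\|^2/k_i$. By Cauchy--Schwarz and \eqref{eq:overlap},
\begin{equation}\label{eq:energy}
\Sys_i\,\E\big|\psi(w)^2-\psi(z)^2\big|\le2/\sqrt{k_i}\le2e_i .
\end{equation}

The test tosses a coin of bias $\psi(w)$, follows a random arc $(w,z,R)$, and draws the one-element lists of $w$ and $z$. It outputs $1$ if the coin succeeded and the two labels violate $R$. We use $\mathrm{opt}=\min$, and accept if $\hat\Theta_i\le600e_i$ for all $i$.

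\paragraph{Completeness.} Let $\viol(x)\le\epsilon$, and use the hypotheses from Lemma~\ref{lem:learn}. A violation requires that $x$ violates the arc, or that a list misses the label given by $x$. For a miss at $z$, we use \eqref{eq:energy} to replace the weight $\psi(w)^2$ by $\psi(z)^2$. This gives
\[
\Theta_i\le\epsilon+2(256e_i+8k_i\epsilon)+2e_i+o(1)\le531e_i+o(1),
\]
so the algorithm accepts.

\paragraph{Soundness.} Suppose the algorithm accepts, so that $\Theta_i\le601e_i$ for all $i$. For each cluster with its seeds, take a minimizing hypothesis and draw one list for each vertex. A labeling never violates a loop. So some outcome is a labeling for which $\E[\psi(w)^2\one\{\text{arc violated}\}]$ is at most the minimum in the definition of $\Theta_i$. Fix such a labeling.

We combine these labelings by correlated sampling \cite{KT02}. Let $\nu=\sum_i(4/r_i^2)\,\Sys_i\E_{\rm seeds}$, viewed as a finite measure on labeled clusters. Clusters arrive over time at rate $\nu$, each with a uniform threshold $h\in[0,1]$. A vertex $w$ takes its label from the first cluster with $h\le\psi(w)^2$, and takes any label if there is none.

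Consider an arc $(w,z)$ whose tail is covered, so that $\int\psi(w)^2\,d\nu\ge1$. Look at the first cluster that accepts either end. The arc is satisfied if this cluster accepts both ends and its labeling satisfies the arc. So the arc is violated with probability at most
\[
\int\Big(\big|\psi(w)^2-\psi(z)^2\big|+\psi(w)^2\,\one\{\text{the cluster violates the arc}\}\Big)\,d\nu .
\]
By Theorem~\ref{thm:cover} and \eqref{eq:energy}, some labeling $x$ has
\[
\viol(x)\le2\mu_{-1}+\sum_{i=0}^I\frac{4\cdot603\,e_i}{r_i^2}=2\mu_{-1}+2412\sum_{i=0}^I\mu_{i-1}^{10/\delta}\le4\mu_{-1}=\frac\eta4 .
\]
Hence $\val_\Phi\ge1-3\eta/4>1-\eta$. \hfill$\square$

\begin{remark}[Query model]\label{rem:query}
The algorithms access the game only to sample from $\pi$, to take steps of the walk, and to run Lemma~\ref{lem:bridge}. Suppose every variable is in between $1$ and $\Delta$ constraints and $m$ is given. Then a sample from $\pi$ costs an expected $O(\Delta)$ adjacency-list queries, by rejection sampling. Each pass in Lemma~\ref{lem:bridge} can be replaced by reading the constraints at the stored vertices. So both theorems hold with $\Delta\,n^{1/2+\delta}\poly(q)$ queries.
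\end{remark}

\begin{thebibliography}{DKKMS18}
\bibitem[ABF26]{ABF26} A. Azarmehr, S. Behnezhad, S. Ferrante. Single-pass streaming CSPs via two-tier sampling. arXiv:2604.01575.
\bibitem[ABS15]{ABS15} S. Arora, B. Barak, D. Steurer. Subexponential algorithms for unique games and related problems. \emph{J. ACM}, 2015.
\bibitem[BL15]{BL15} S. Banerjee, P. Lofgren. Fast bidirectional probability estimation in Markov models. arXiv:1507.05998.
\bibitem[DKKMS18]{DKKMS18} I. Dinur, S. Khot, G. Kindler, D. Minzer, M. Safra. Towards a proof of the 2-to-1 games conjecture? STOC 2018.
\bibitem[FMW25]{FMW25} Y. Fei, D. Minzer, S. Wang. A dichotomy theorem for multi-pass streaming CSPs. STOC 2026.
\bibitem[FMW26]{FMW26} Y. Fei, D. Minzer, S. Wang. Near-optimal space lower bounds for streaming CSPs. arXiv:2604.01400.
\bibitem[FR26]{FR26} Y. Fei, R. Rubinfeld. Testing bipartiteness in logarithmic rounds. arXiv:2606.13583.
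\bibitem[GR99]{GR99} O. Goldreich, D. Ron. A sublinear bipartiteness tester for bounded degree graphs. \emph{Combinatorica}, 1999.
\bibitem[JK24]{JK24} A. V. Jha, A. Kumar. A sublinear time tester for Max-Cut on clusterable graphs. ICALP 2024.
\bibitem[Kho02]{Kho02} S. Khot. On the power of unique 2-prover 1-round games. STOC 2002.
\bibitem[KMS18]{KMS18} S. Khot, D. Minzer, M. Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. FOCS 2018.
\bibitem[Kol11]{Kol11} A. Kolla. Spectral algorithms for unique games. \emph{Computational Complexity}, 2011.
\bibitem[KT02]{KT02} J. Kleinberg, \'E. Tardos. Approximation algorithms for classification problems with pairwise relationships. \emph{J. ACM}, 2002.
\bibitem[KV15]{KV15} S. Khot, N. Vishnoi. The unique games conjecture, integrality gap for cut problems and embeddability of negative-type metrics into $\ell_1$. \emph{J. ACM}, 2015.
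\bibitem[LBG15]{LBG15} P. Lofgren, S. Banerjee, A. Goel. Bidirectional PageRank estimation: from average-case to worst-case. arXiv:1507.08705.
\bibitem[MG82]{MG82} J. Misra, D. Gries. Finding repeated elements. \emph{Science of Computer Programming}, 1982.
\bibitem[Ope26]{Ope26} OpenAI. The Unique Games Theorem. Preprint, September 2026.
\bibitem[PY23]{PY23} P. Peng, Y. Yoshida. Sublinear-time algorithms for Max Cut, Max E2Lin$(q)$, and Unique Label Cover on expanders. SODA 2023.
\bibitem[Rag08]{Rag08} P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? STOC 2008.
\bibitem[Sin25]{Sin25} N. G. Singer. Nine lower bound conjectures on streaming approximation algorithms for CSPs. arXiv:2510.10714.
\bibitem[SSSV25]{SSSV25} R. R. Saxena, N. G. Singer, M. Sudan, S. Velusamy. Streaming algorithms via local algorithms for maximum directed cut. SODA 2025.
\bibitem[Ste10]{Ste10} D. Steurer. Subexponential algorithms for $d$-to-$1$ two-prover games and for certifying almost perfect expansion. Manuscript, 2010.
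\bibitem[STV26]{STV26} N. G. Singer, M. Tulsiani, S. Velusamy. Optimal single-pass streaming lower bounds for approximating CSPs. arXiv:2604.08731.
\bibitem[Yos26]{Yos26} Y. Yoshida. Tolerant testing for bipartiteness and unique games. arXiv:2605.17760.
\end{thebibliography}

\end{document}
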